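\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\Pnm}{\cP_{n,m}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Random symmetrisation and the structure of \\ sparse graphs in a hereditary property}
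\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classical theorems on the number and typical structure of the graphs in a hereditary property describe only its dense members. Morris, Samotij, and Saxton proved that a typical sparse graph with no induced $4$-cycle is close to a split graph, and asked what happens in a general hereditary property.

We study this question for all properties defined by finitely many forbidden induced subgraphs. For $n^{2-\eps}\le m\ll n^2$, we determine the number of members with $n$ vertices and $m$ edges up to a factor $e^{O(m)}$, and in many cases up to a factor $e^{o(m)}$. When some bipartite graph is forbidden, the answer is given by a degenerate Tur\'an problem on about $n^2/m$ vertices, and every such problem arises. Under a regularity assumption on that problem, we show that a typical member consists of an almost-independent set and some almost-cliques. If all split graphs are allowed, then the number of almost-cliques is an explicit constant when the Tur\'an exponent is below $3/2$, and has order $(n^2/m)\log(n^2/m)$ when it is above $3/2$. For induced-$K_{s,t}$-free graphs, our counting bounds reach the $2$-density threshold up to a polylogarithmic factor. The main tool is a martingale version of Zykov symmetrisation that can be applied to containers.
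\end{abstract}

\maketitle

\section{Introduction}

A property of graphs is \emph{hereditary} if it is preserved by the deletion of vertices. The study of the typical members of such properties goes back to the work of Erd\H{o}s, Kleitman, and Rothschild~\cite{EKR} on triangle-free graphs. For induced subgraphs it was begun by Pr\"omel and Steger~\cite{PS}, who showed that almost every graph with no induced $C_4$ is a \emph{split graph}, that is, can be partitioned into a clique and an independent set. A general theory followed. Alekseev~\cite{Al} and Bollob\'as and Thomason~\cite{BT97} counted the $n$-vertex members of any hereditary property up to a factor $2^{o(n^2)}$, and Alon, Balogh, Bollob\'as, and Morris~\cite{ABBM} proved that almost all of them split, apart from a few vertices, into boundedly many parts of low complexity.

Graphs with $o(n^2)$ edges are too few to be seen by these theorems. Let us write $\Pnm$ for the family of graphs in $\cP$ with vertex set $V=\{1,\dots,n\}$ and $m$ edges.

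\begin{quest}\label{q:main}
Let $\cP$ be hereditary and let $m\ll n^2$. How large is $\Pnm$, and what is the structure of most of its members?
\end{quest}

When the density is a positive constant, the regularity lemma is available. Bollob\'as and Thomason~\cite{BT00} and Marchant and Thomason~\cite{MT10,MT11} expressed the probability that $G(n,p)\in\cP$, for fixed $p$, as an optimum over certain coloured graphs called types. At a fixed edge density, induced-$C_5$-free graphs were counted by B\"ottcher, Taraz, and W\"urfl~\cite{BTW}, claw-free graphs were described by Perkins and van der Poel~\cite{PvdP}, and van der Poel~\cite{vdP} recently treated all stars and the $4$-cycle.

In the sparse range, the container method of Balogh, Morris, and Samotij~\cite{BMS} and Saxton and Thomason~\cite{ST} deals with non-bipartite forbidden subgraphs. Morris, Samotij, and Saxton~\cite{MSS} developed an asymmetric version of the method and proved that a typical induced-$C_4$-free graph is close to a split graph when $n^{4/3}(\log n)^4\le m\ll n^2$. Kalvari and Samotij (see~\cite[Theorem~6.2]{MSS}) used the same lemma to show that if $H$ is not bipartite, then above the $2$-density threshold a typical sparse induced-$H$-free graph is close to $(\chi(H)-1)$-partite. The problem of finding a sparse counterpart of the theorem of Alon, Balogh, Bollob\'as, and Morris was posed in~\cite[Section~6.2]{MSS}.

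In this paper we address this problem for all properties with finitely many forbidden induced subgraphs, in a polynomial range of densities. It turns out that the $4$-cycle shows only one of several possible behaviours. For example, a typical sparse induced-$K_{3,3}$-free graph is far from split, and its edges are spread over an unbounded number of small almost-cliques.

\subsection{The number of sparse graphs in a hereditary property}

We call $\cP$ \emph{finitely defined} if it consists of the graphs with no induced subgraph in some finite family $\HH$. We always assume that each member of $\HH$ has an edge, since otherwise $\Pnm$ is empty for $m\ll n^2$, by Tur\'an's theorem. Let $\HH^\circ$ be obtained by deleting the isolated vertices of each member of $\HH$. Our results involve three invariants.
\begin{itemize}
\item Let $r=\min\{\chi(H):H\in\HH\}-1$. Thus $r\ge2$ if and only if $\cP$ contains all bipartite graphs.
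\item If $r=1$, let $k\ge0$ be the largest integer such that $\cP$ contains every graph that becomes a disjoint union of at most $k$ cliques after the deletion of an independent set. Thus $k\ge1$ if and only if $\cP$ contains all split graphs.
\item Let $\FF$ be the finite family of graphs obtained by partitioning the vertex set of a member of $\HH^\circ$ into cliques and contracting each clique to a vertex.
\end{itemize}
A graph is \emph{$\FF$-free} if it has no subgraph, induced or not, in $\FF$. Let $\ex(j,\FF)$ and $\rho(j)$ be the largest number of edges and the largest adjacency eigenvalue of an $\FF$-free graph with at most $j$ vertices (both are zero if no such graph has an edge). Put
\[
\Lambda(j)=\rho(j)+\sqrt j,\qquad L=\log\frac{n^2}{m},\qquad N=\frac{n^2L}{m}.
\]

\begin{thm}\label{thm:count}
For every finitely defined hereditary property $\cP$ there is an $\eps>0$ such that the following hold whenever $n^{2-\eps}\le m\ll n^2$.
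\begin{enumerate}[label=(\alph*)]
\item If $r\ge2$, then $|\Pnm|^{1/m}=\big(1-1/r+o(1)\big)\,en^2/(2m)$.
\item If $r=1$ and $k\ge1$, then
\[
|\Pnm|^{1/m}=\Theta\big(\Lambda(N)/L\big).
\]
If moreover $\ex(j,\FF)=O(j^\alpha)$ for some $\alpha<3/2$, then
\[
|\Pnm|^{1/m}=\big(1+o(1)\big)\sqrt{\frac{2ekn^2}{mL}}.
\]
\item If $r=1$ and $k=0$, then $\rho=\sup_j\rho(j)$ is finite and $|\Pnm|^{1/m}\le\gamma+o(1)$, where $\gamma\ge1$ solves $\gamma=(1+1/\gamma)^\rho$. Equality holds if $\rho>0$.
\end{enumerate}
\end{thm}

As we show in Section~\ref{sec:weighted}, the function $\Lambda$ is tied to the usual Tur\'an number by
\begin{equation}\label{eq:Lambda}
\Lambda(j)=\begin{cases}
\Theta(j^{1/2})&\text{if $\ex(j,\FF)=O(j^\alpha)$ with $\alpha<3/2$, or if $k=1$},\\
\Theta(j^{\alpha-1})&\text{if $\ex(j,\FF)=\Theta(j^\alpha)$ with $\alpha>3/2$}.
\end{cases}
\end{equation}
The scale $N$ appears for the following reason. In case (b), prescribing an edge costs a factor $e^{\Theta(L)}$, so one can afford to prescribe about $m/L$ edges. This is just enough to divide $V$ into $N$ cliques. If we place an $\FF$-free graph on these cliques and add arbitrary edges between adjacent cliques, we remain in $\cP$.

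For instance, if $\HH=\{K_{3,3}\}$, then every bipartite $K_{3,3}$-free graph is $\FF$-free, so Brown's construction~\cite{Br} gives $\ex(j,\FF)=\Theta(j^{5/3})$ and
\[
|\Pnm|^{1/m}=\Theta\big((n^2/m)^{2/3}L^{-1/3}\big).
\]
The relevance of Brown's graphs to this property at small constant densities was discovered by Marchant and Thomason~\cite{MT10}; see also the work of Martin and McKay~\cite{MM} on $K_{2,t}$. For claw-free graphs, $\rho=1$ and $\gamma$ is the golden ratio, in agreement with the constant-density result of~\cite{PvdP}.

Theorem~\ref{thm:count} shows that the growth rates of sparse hereditary families have a large gap, and that above this gap there are no others on the polynomial scale.

\begin{cor}\label{cor:range}
\begin{enumerate}[label=(\alph*)]
\item For every hereditary property $\cP$, finitely defined or not, there is an $\eps>0$ such that one of the following holds throughout the range $n^{2-\eps}\le m\ll n^2$:
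\begin{gather*}
|\Pnm|^{1/m}=O(1),\qquad |\Pnm|^{1/m}=\Theta(n^2/m),\\
\text{or}\qquad (n^2/m)^{1/2-o(1)}\le|\Pnm|^{1/m}\le(n^2/m)^{1-\eps}.
\end{gather*}
\item For every finite family $\JJ$ that contains a bipartite graph, there is a finitely defined property with $r=1$ whose $\FF$-free graphs are precisely the $\JJ$-free graphs. In particular, for every rational $\beta\in[1/2,1]$, some finitely defined property satisfies $|\Pnm|^{1/m}=(n^2/m)^{\beta+o(1)}$ in the range of Theorem~\ref{thm:count}.
\end{enumerate}
\end{cor}

\subsection{The typical structure}

An \emph{$\eta$-decomposition} of a graph $G$ is a partition $V(G)=V_0\cup V_1\cup\dots\cup V_t$ in which $V_0$ spans at most $\eta\, e(G)$ edges and each of $V_1,\dots,V_t$ induces a graph of density at least $1-\eta$. Having such a decomposition with $t=1$ is what is called being \emph{$\eta$-close to a split graph} in~\cite{MSS}. We write a.a.s.\ for `with probability $1-o(1)$'.

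\begin{thm}\label{thm:structure}
Let $\cP$ and $m$ be as in Theorem~\ref{thm:count}, fix $0<\eta<1$, and let $G$ be a uniformly random member of $\Pnm$. The following hold a.a.s., with implied constants depending on $\cP$ and $\eta$.
\begin{enumerate}[label=(\alph*)]
\item If $r\ge2$, then $G$ can be made $r$-partite by deleting at most $\eta m$ edges.
\item If $r=1$, $k\ge1$, and $\Lambda(j)=\Theta(j^\beta)$ for some $\beta$, then $G$ has an $\eta$-decomposition with $\sum_{i\ge1}|V_i|^2=\Theta(m/L)$ and $|V_i|=\Omega(n/N)$ for all $i\ge1$. Furthermore:
\begin{enumerate}[label=(b\arabic*)]
\item If $\ex(j,\FF)=O(j^\alpha)$ for some $\alpha<3/2$, then one can take $t=k$ and $|V_i|=(1+o(1))\sqrt{2m/(kL)}$ for $1\le i\le k$, with density at most $\eta$ between any two of these sets.
\item If $\beta>1/2$, then one can take $t=\Theta(N)$ and $|V_i|=\Theta(n/N)$ for all $i\ge1$. Also, every vertex set that meets more than $\eta m$ edges has size $\Omega(n)$.
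\end{enumerate}
\item If $r=1$, $k=0$, and $\rho>0$, then there are an $\eta$-decomposition of $G$ and an $\FF$-free graph $F$ on $\{1,\dots,t\}$, with largest eigenvalue at least $\rho-\eta$, such that all but $\eta m$ edges of $G$ lie inside some $V_i$ with $i\ge1$ or between some $V_i$ and $V_j$ with $ij\in F$.
\end{enumerate}
\end{thm}

Part (a) is essentially the theorem of Kalvari and Samotij, which holds in a wider range, and we include it only for completeness. Our contribution lies in parts (b) and (c) of the two theorems.

\subsection{Complete bipartite graphs}

The constant $\eps$ that our general argument provides is very small. For complete bipartite graphs we can count down to the threshold.

\begin{thm}\label{thm:Kst}
Let $2\le s\le t$, let $\theta=(s+t-2)/(st-1)$, and let $\cP$ be the property of having no induced $K_{s,t}$. There is a constant $C$ such that the following hold.
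\begin{enumerate}[label=(\alph*)]
\item If $n\ll m\ll n^{2-\theta}$, then $|\Pnm|^{1/m}=(1+o(1))\,en^2/(2m)$.
\item If $n^{2-\theta}(\log n)^C\le m\ll n^2$, then $|\Pnm|^{1/m}=O\big((n^2/m)^{1-1/s}L^{-1/s}\big)$.
\item If $\ex(j,K_{s,t})=\Omega(j^{2-1/s})$, then the bound in (b) is sharp up to a constant factor. If also $s\ge3$, then in that range almost no member of $\Pnm$ is $1/4$-close to a split graph.
\end{enumerate}
\end{thm}

Part (a) is a standard deletion argument. The hypothesis of (c) holds whenever $t>(s-1)!$, see~\cite{ARS}. It was asked in~\cite{MSS} whether the number of edges of $G(n,p)$, conditioned to have no induced copy of a given bipartite graph, always stays almost constant over a long range of $p$. We obtain a positive answer for all $K_{s,t}$ with $s,t\ge2$.

\begin{cor}\label{cor:flat}
If $n^{-\theta}\le p\le n^{-\theta(1-1/s)}$, then $G(n,p)$ conditioned to have no induced $K_{s,t}$ a.a.s.\ has between $\Omega(n^{2-\theta})$ and $n^{2-\theta}(\log n)^C$ edges.
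\end{cor}

\subsection{Random symmetrisation}

Following~\cite{MSS}, a \emph{pregraph} is a pair $(M,E)$ of edge-disjoint graphs on $V$. It \emph{contains} the graphs $G$ with $E\subseteq G\subseteq E\cup M$, and the edges of $M$ are called \emph{mixed}. The container method covers $\cP$ by pregraphs with few potential copies of the forbidden graphs. The difficulty is to understand these pregraphs when both $M$ and $E$ have polynomially small density.

Our aim is to turn $E$ into a disjoint union of cliques without adding edges to $E$ or losing mixed edges. This suggests Zykov symmetrisation, which was applied to types in~\cite{MT10}. A deterministic symmetrisation, however, might clone exactly those vertices that form one of the few forbidden configurations. We therefore choose the vertices to be cloned at random.

Let $E$ be a graph on a set $W\subseteq V$. The \emph{pivot process} on $E$ repeats the following step until no vertices remain: choose a remaining vertex $u$ uniformly at random, call it a \emph{pivot}, let $V_u$ consist of $u$ and its remaining neighbours, and remove $V_u$. The pivots form an independent set and the sets $V_u$ form a partition $\Pi$ of $W$. Let $E_\Pi$ be the union of the complete graphs on the parts of $\Pi$. The \emph{weight vector} $x$ is defined by $x_u=|V_u|$ if $u$ is a pivot and $x_u=0$ otherwise.

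\begin{lemma}\label{lem:pivot}
The pivot process has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\Ex[x_v]=1$ for all $v\in W$, and $\Ex[x_vx_w]\ge1$ for all distinct $v,w$ with $vw\notin E$.
\item $\Ex\big[e(E_\Pi)+\tfrac13|E\triangle E_\Pi|\big]=e(E)$.
\item Let $Q(y)=\sum_{vw\in M}y_vy_w+\sum_vc_vy_v$, where $M$ is a graph on $W$ that is edge-disjoint from $E$ and $0\le c_v\le n$. Then, for all $\lambda>0$,
\[
\Pr\big(Q(x)\le Q(\one)-\lambda\big)\le 8n\,\Delta(E)\big(Q(\one)+e(E)\big)/\lambda^2.
\]
\end{enumerate}
\end{lemma}

The process is the correlation clustering algorithm of Ailon, Charikar, and Newman~\cite{ACN}, and the counting of triples behind (b) comes from their analysis. Parts (a) and (b) say that it is also a symmetrisation that loses nothing on average. It makes a strict gain unless $E$ is already close to a disjoint union of cliques, much as in F\"uredi's proof~\cite{Fu} of the stability of Tur\'an's theorem.

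\subsection{Organisation of the paper}

Lemma~\ref{lem:pivot} is proved in Section~\ref{sec:pivot}. Section~\ref{sec:containers} constructs the containers and shows that the mixed edges between pivots form an almost $\FF$-free graph, and Section~\ref{sec:weighted} studies weighted graphs of this kind. Case (b) of Theorems~\ref{thm:count} and~\ref{thm:structure} occupies Section~\ref{sec:split}; the other cases and Corollary~\ref{cor:range} are in Section~\ref{sec:other}. Section~\ref{sec:Kst} treats complete bipartite graphs and Section~\ref{sec:open} lists what remains open.

We identify a graph with its edge set, and occasionally with its adjacency matrix. We write $e_G(W)$ for the number of edges of $G$ inside $W$ and $\|x\|$ for the Euclidean norm. Throughout, $n$ is large, all asymptotic estimates are uniform over the pregraphs considered, and
\begin{equation}\label{eq:ell}
\ell=\sqrt{m/L},\qquad\text{so that}\qquad N=n^2/\ell^2\to\infty\quad\text{and}\quad \ell n/m=e^{L/2}/\sqrt L\to\infty.
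\end{equation}

\section{The proof of the symmetrisation lemma}\label{sec:pivot}

Let $R_j$ be the set of vertices that remain after $j$ steps. Let $x^j$ be the vector that equals $1$ on $R_j$, equals $|V_u|$ at each of the first $j$ pivots $u$, and vanishes elsewhere. The sequence $(x^j)$ starts at $\one$ and ends at $x$. If the next pivot is $u$, then
\[
x^{j+1}-x^j=z_u:=\sum_{v\in R_j\,:\,uv\in E}(\mathbf e_u-\mathbf e_v),
\]
where $\mathbf e_v$ denotes a coordinate vector. Since $\sum_{u\in R_j}z_u=0$, the sequence is a martingale. Two coordinates of $z_u$ can have opposite signs only if they are adjacent in $E$. Hence $x^j_vx^j_w$ is a submartingale when $vw\notin E$, which proves (a).

For (b), consider the induced three-vertex paths of $E[R_j]$. The pairs of $E_\Pi\setminus E$ inside $V_u$ correspond bijectively to such paths with middle vertex $u$. The edges of $E$ between $V_u$ and $R_{j+1}$ correspond bijectively to such paths with an end at $u$. Averaging over $u$ and summing over $j$ gives
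\begin{equation}\label{eq:twice}
\Ex|E\setminus E_\Pi|=2\,\Ex|E_\Pi\setminus E|.
\end{equation}
Thus $e(E)-\Ex[e(E_\Pi)]$ and $\frac13\Ex|E\triangle E_\Pi|$ are both equal to $\Ex|E_\Pi\setminus E|$.

For (c), note that $u$ has no $M$-neighbour in $V_u$, and therefore
\[
Q(x^{j+1})-Q(x^j)=D_j+e_M(V_u),\qquad\text{where}\quad D_j=\sum_{v\in V_u}\big(\partial_uQ(x^j)-\partial_vQ(x^j)\big).
\]
The $D_j$ are martingale differences. Consequently $Q(x)\ge Q(\one)+\sum_jD_j$ and, by~\eqref{eq:twice}, $\Ex[Q(x)]\le Q(\one)+e(E)$. Each partial derivative lies in $[0,2n]$, so $|D_j|\le2n\Delta(E)$. Also, $D_j$ is a difference of two non-negative terms with the same mean, so
\[
\Ex|D_j|\le2\,\Ex\big[|V_u|\,\partial_uQ(x^j)\big]=2\,\Ex\big[x_u\,\partial_uQ(x)\big],
\]
where $u$ is pivot number $j+1$, and all terms are zero if the process has ended. The equality holds because $\partial_uQ$ is an affine function that takes the same value at $x^j$ and $x^{j+1}$. Since $\sum_ux_u\partial_uQ(x)\le2Q(x)$, we obtain
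\[
\Ex\Big[\Big(\sum_jD_j\Big)^2\Big]=\sum_j\Ex[D_j^2]\le8n\Delta(E)\,\Ex[Q(x)],
\]
and (c) follows from Chebyshev's inequality. \qed

\section{Containers and templates}\label{sec:containers}

Fix a finitely defined property $\cP$, and let $h$ be the largest order of a member of $\HH$.

\subsection{Containers}

A \emph{$(k_0,k_1)$-uniform hypergraph} $\GG$ is a multiset of pairs $(A_0,A_1)$ of disjoint vertex sets of sizes $k_0$ and $k_1$. A vertex set \emph{satisfies} $\GG$ if there is no $(A_0,A_1)\in\GG$ such that it avoids $A_0$ and contains $A_1$. Let $\Delta_{(i_0,i_1)}(\GG)$ be the maximum, over sets $T_0$ and $T_1$ of sizes $i_0$ and $i_1$, of the number of $(A_0,A_1)\in\GG$ with $T_0\subseteq A_0$ and $T_1\subseteq A_1$. We use the following special case of the asymmetric container lemma.

\begin{thm}[{\cite[Theorem~1.4]{MSS}}]\label{thm:MSS}
Let $\GG$ be a non-empty $(k_0,k_1)$-uniform hypergraph on $v$ vertices, where $k_0+k_1>0$. Let $K>0$ and let $B$ and $m$ be positive integers such that
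\begin{equation}\label{eq:codeg}
\Delta_{(i_0,i_1)}(\GG)\le K\,B^{i_0+i_1-1}m^{-i_0}v^{-i_1}\,e(\GG)
\end{equation}
for all $0\le i_0\le k_0$ and $0\le i_1\le k_1$, not both zero. Put $\delta=2^{-(k_0+k_1)(k_0+k_1+1)}/K$. Then the sets of size at most $m$ that satisfy $\GG$ can be divided into at most $\binom v{\le k_0B}\binom v{\le k_1B}$ classes with the following property. In each class, either all members avoid a common set of at least $\delta v$ vertices, or $k_0>0$ and all members contain a common set of at least $\delta m$ vertices.
\end{thm}

A \emph{potential copy} of $H$ in $(M,E)$ is an injection $V(H)\to V$ that maps edges into $E\cup M$ and maps no non-edge into $E$. The next lemma is standard, cf.~\cite{ST}.

\begin{lemma}\label{lem:cont}
Let $\sigma=1/(2h^2)$. The members of $\cP$ with vertex set $V$ are covered by at most $\exp(n^{2-\sigma})$ pregraphs, each having at most $n^{v(H)-\sigma}$ potential copies of each $H\in\HH$.
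\end{lemma}

\begin{proof}
Encode a graph as a subset of $\binom V2\times\{0,1\}$ by recording the status of each pair, and a pregraph as the union of the graphs it contains. Suppose that a pregraph has more than $n^{v(H)-\sigma}$ potential copies of $H$. They define a $\big(0,\binom{v(H)}2\big)$-uniform hypergraph on its $\Theta(n^2)$ elements, with $\Delta_{(0,1)}=O(n^{v(H)-2})$ and $\Delta_{(0,i)}=O(n^{v(H)-3})$ for $i\ge2$. So~\eqref{eq:codeg} holds with $K=n^{2\sigma}$, $B=\lceil n^{2-4\sigma}\rceil$, and $\binom n2$ in place of $m$. We may therefore replace the pregraph by $\exp(O(n^{2-4\sigma}\log n))$ pregraphs, each with $\Omega(n^{2-2\sigma})$ fewer elements. Starting from $M=K_n$, this procedure ends after $O(n^{2\sigma})$ rounds.
\end{proof}

In Sections~\ref{sec:containers}--\ref{sec:other} we assume that $n^{2-\eps}\le m\ll n^2$, where
\[
R=4^h,\qquad \sigma'=\frac{\sigma}{2R^{h^2}},\qquad \eps=\frac{\sigma'}{10h^2}.
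\]
A \emph{container} is a pregraph from Lemma~\ref{lem:cont} with $e(E)\le m$; there are $e^{o(m)}$ of them. The \emph{volume} of a pregraph is the number $\vol(M,E)=\binom{e(M)}{m-e(E)}$ of graphs with $m$ edges that it contains. A container is \emph{large} if its volume is at least $\exp(-2n^{2-\sigma})|\Pnm|$. Almost every member of $\Pnm$ lies in a large container.

We record three elementary estimates, valid whenever $n\ll m\ll n^2$. First, by Stirling's formula and~\eqref{eq:ell}, if $a=O(\ell^2)$ and $\Omega(\ell n)\le b\le n^2$, then
\begin{equation}\label{eq:stirling}
\binom b{m-a}^{1/m}=\big(e+o(1)\big)\Big(\frac bm\Big)^{1-a/m}\qquad\text{and}\qquad\frac L3\le\log\frac bm\le L.
\end{equation}
Second, if $e(E)=\tau\ell^2$ and $e(M)\le\lambda(e(E)+\ell^2)$ for some $\lambda\ge\sqrt N$, then
\begin{equation}\label{eq:vol}
\vol(M,E)\le(6\lambda/L)^m\,e^{(1-\tau)m/6}.
\end{equation}
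Indeed, the volume is at most $z^{e(E)-m}(1+z)^{e(M)}$ for every $z>0$, and we take $z=L/(6\lambda)\le e^{-L/3}$. Third, if $X\subseteq M$, then the proportion of the $m$-edge graphs in $(M,E)$ that have at least $j$ edges in $X$ is at most
\begin{equation}\label{eq:sample}
\binom{|X|}j\Big(\frac m{e(M)}\Big)^j\le\Big(\frac{e|X|m}{j\,e(M)}\Big)^j.
\end{equation}
This is $e^{-\Omega(m)}$ when $|X|\le\eta\,e(M)/10$ and $j=\lceil\eta m/2\rceil$.

\subsection{Templates and tame graphs}

From here to the end of Section~\ref{sec:split}, assume that $r=1$. A \emph{template} is a graph $F$ whose vertices are coloured black and white; this is a special kind of type in the sense of~\cite{BT00}. A \emph{fitting} of a graph $G$ into $F$ is a map $V(G)\to V(F)$ under which black vertices have cliques as preimages, white vertices have independent sets as preimages, and each edge between different preimages is mapped to an edge of $F$. Preimages may be empty. A template is \emph{admissible} if no member of $\HH^\circ$ has a fitting into it.

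An all-black template is admissible if and only if it is $\FF$-free. Also, $k$ is the largest number of leaves of an admissible star with a white centre and black leaves. Since $\HH^\circ$ contains a bipartite graph, we have $k\le h-2$, and an admissible template has no adjacent white vertices. Hence white vertices of admissible templates have degree at most $k$.

Given non-negative weights $x$ on the vertices of $F$, put
\[
a(F,x)=\frac12\sum_{u\text{ black}}x_u^2\qquad\text{and}\qquad b(F,x)=\sum_{uv\in F}x_ux_v.
\]

\begin{obs}\label{obs:lower}
If $F$ is admissible, $v(F)=O(n^{2\eps})$, and $\|x\|_1\le n$, then there is a pregraph with $e(E)=a(F,x)+o(\ell^2)$ and $e(M)=b(F,x)+o(\ell^2)$ that contains only members of $\cP$.
\end{obs}

\begin{proof}
Take disjoint sets $V_u$ of sizes $\lfloor x_u\rfloor$. Let $E$ consist of the pairs inside the sets $V_u$ with $u$ black, and let $M$ consist of the pairs between $V_u$ and $V_v$ with $uv\in F$. Any other vertices are isolated. An induced copy of some $H\in\HH$ would give a fitting of its non-isolated vertices into $F$. The rounding errors are $O(n^{1+2\eps})$.
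\end{proof}

\begin{defn}
An uncoloured graph $F$ is \emph{tame} if, when all its vertices are coloured black, no member of $\HH^\circ$ has a fitting into $F$ in which each vertex of $F$ of degree at most $k$ has at most one preimage.
\end{defn}

\begin{obs}\label{obs:tame}
\begin{enumerate}[label=(\roman*)]
\item Edgeless graphs and $\FF$-free graphs are tame. Tameness is preserved by taking subgraphs and by adding isolated vertices.
\item A tame graph contains no $K_{k+1,h}$, and its vertices of degree greater than $k$ induce an $\FF$-free graph.
\item A graph that is not tame has no admissible colouring, and has an induced subgraph on at most $h^2$ vertices that is not tame.
\end{enumerate}
\end{obs}

\begin{proof}
Part (i) and the second statement in (ii) are immediate, as members of $\HH^\circ$ have no isolated vertices. Some member of $\HH^\circ$ fits into the star with a white centre and $k+1$ black leaves. Splitting the preimage of the centre into singletons gives a fitting into the all-black $K_{k+1,h}$, whose degrees all exceed $k$. This proves (ii).

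For (iii), take a fitting that witnesses the failure of tameness. It remains a fitting under every colouring in which the vertices of degree greater than $k$ are black. It also remains a witness in the subgraph induced by its image together with $k+1$ neighbours of each image vertex of degree greater than $k$. This subgraph has at most $h(k+2)\le h^2$ vertices.
\end{proof}

\subsection{The pivots span a tame graph}

Fix a container $(M,E)$, and let $Z$ be the set of vertices of $E$-degree greater than $n/(4h)$. Note that $|Z|\le8hm/n=o(n)$. Call a set $S\subseteq V\setminus Z$ \emph{bad} if it is independent in $E$ and $M[S]$ is not tame. The next proof uses the box argument of Erd\H{o}s~\cite{Er}.

\begin{lemma}\label{lem:bad}
For each $s\le h^2$, there are at most $n^{s-\sigma'}$ bad sets of size $s$.
\end{lemma}

\begin{proof}
A potential copy in $V\setminus Z$ of a graph with at most $h$ vertices can be extended by an isolated vertex of $V\setminus Z$ in at least $n/2$ ways. So each $H\in\HH^\circ$ has $O(n^{v(H)-\sigma})$ potential copies in $V\setminus Z$.

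Suppose that the lemma fails. Then there are a non-tame graph $F$ on $\{1,\dots,s\}$ and a set $T\subseteq V^s$ of density $\xi=\Omega(n^{-\sigma'})$ whose members are ordered bad sets on which $M$ induces $F$. Choose vertices $v_{i,j}\in V$, for $i\le s$ and $j\le R$, uniformly and independently. By $s$ applications of Jensen's inequality, with probability at least $\xi^{R^s}=\Omega(n^{-\sigma/2})$ all $R^s$ tuples $(v_{1,j_1},\dots,v_{s,j_s})$ lie in $T$.

Suppose that this happens and that the vertices are distinct. By Ramsey's theorem, each set $\{v_{i,1},\dots,v_{i,R}\}$ contains $h$ vertices that form a clique or an independent set in $E$; colour $i$ black or white accordingly. This colouring of $F$ is not admissible, and a fitting into it yields a potential copy of a member of $\HH^\circ$ among the chosen vertices, avoiding $Z$. But the probability of such a copy, or of a repeated vertex, is only $O(n^{-\sigma})$.
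\end{proof}

\begin{lemma}\label{lem:early}
Suppose that a random process selects an $E$-independent set of at most $2n^{2\eps}$ vertices of $V\setminus Z$ one at a time, each uniformly from a set determined by the earlier choices. Call a selected vertex \emph{early} if that set has at least $n^{1-3\eps}$ elements. Then, with probability at least $1-n^{-3\eps}$, the early vertices induce a tame subgraph of $M$.
\end{lemma}

\begin{proof}
A given $s$-set consists of early vertices with probability at most $(2n^{5\eps-1})^s$. By Observation~\ref{obs:tame}(iii) and Lemma~\ref{lem:bad}, the probability of failure is $O(n^{5\eps h^2-\sigma'})$.
\end{proof}

Now let $W\subseteq V\setminus Z$, and run the pivot process on a graph $E^+\supseteq E[W]$ with vertex set $W$ and independence number at most $n^{2\eps}$. Let $F$ be the graph on $W$ formed by the mixed edges between early pivots if this graph is tame, and let $F$ be edgeless otherwise. The pivots that are not early have total weight less than $n^{1-3\eps}$. Therefore Lemmas~\ref{lem:pivot}(a) and~\ref{lem:early} give
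\begin{equation}\label{eq:F}
\Ex[b(F,x)]\ge|M[W]\setminus E^+|-2n^{2-3\eps}.
\end{equation}

To \emph{pad} a graph with $j$ blocks is to split its vertices into $j$ sets, as equally as possible, and add all pairs inside these sets. Padding $E[W]$ with $\lfloor n^{2\eps}\rfloor$ blocks adds only $o(\ell^2)$ edges. Since $\|x\|^2=|W|+2e(E_\Pi)$, inequality~\eqref{eq:F} and Lemma~\ref{lem:pivot}(b) yield the main result of this section.

\begin{prop}\label{prop:average}
For every container $(M,E)$ and every $W\subseteq V\setminus Z$, there are a random partition $\Pi$ of $W$ into at most $n^{2\eps}$ parts and a random tame graph $F$ with weights $x$, whose non-zero weights are the sizes of the parts of $\Pi$, such that
\[
\Ex[b(F,x)]\ge e_M(W)-o(\ell^2)\quad\text{and}\quad
\Ex\Big[\frac{\|x\|^2}2+\frac{|E[W]\triangle E_\Pi|}3\Big]\le e_E(W)+o(\ell^2).
\]
\end{prop}

\section{Weighted tame graphs}\label{sec:weighted}

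In this section, $F$ is a tame graph with weights $x_1\ge x_2\ge\dots\ge0$, extended by zeros where necessary, and the weight of an edge $uv$ is $x_ux_v$. Implied constants depend only on $\cP$ and the stated hypotheses. Note that the edges spanned by any $q$ vertices have total weight at most $q\|x\|^2$. The first proof uses a block decomposition familiar from compressed sensing~\cite{CRT}.

\begin{lemma}\label{lem:spectral}
For every real $j\ge2$, we have $b(F,x)=O\big(\Lambda(j)(\|x\|^2+\|x\|_1^2/j)\big)$.
\end{lemma}

\begin{proof}
The edges at vertices of degree at most $k$ have total weight at most
\[
\sqrt k\,\|x\|\,\|x\|_1\le\sqrt{kj}\,\big(\|x\|^2+\|x\|_1^2/j\big).
\]
So we may assume that $F$ is $\FF$-free. Cut $x$ into consecutive blocks $y^1,y^2,\dots$ of $q=\lfloor j/2\rfloor$ coordinates. Any two blocks induce a graph whose largest eigenvalue is at most $\rho(j)$, and $\|y^{i+1}\|\le\|y^i\|_1/\sqrt q$. Hence
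\[
2b(F,x)\le\rho(j)\Big(\sum_i\|y^i\|\Big)^2\le\rho(j)\big(\|x\|+\|x\|_1/\sqrt q\big)^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:dyadic}
Suppose that $\ex(j,\FF)=O(j^\alpha)$, where $\alpha\ge1$. Then the edges whose smaller endpoint lies in $[2^i,2^{i+1})$ have total weight $O\big(2^{i(\alpha-3/2)}\|x\|\,\|x\|_1\big)$.
\end{lemma}

\begin{proof}
Let $I_q=[q2^i,(q+1)2^i)$ for $q\ge1$. By Observation~\ref{obs:tame}, any $j$ vertices span at most $kj+\ex(j,\FF)$ edges. So the edges between $I_1$ and $I_q$ have total weight $O(2^{i\alpha}x_{2^i}x_{q2^i})$. Now sum over $q$, using $x_{2^i}\le2^{-i/2}\|x\|$ and $\sum_qx_{q2^i}\le2^{-i}\|x\|_1$.
\end{proof}

Taking $x$ to be a non-negative unit eigenvector, we find under the same hypothesis that
\begin{equation}\label{eq:rho}
\frac{2\,\ex(j,\FF)}j\le\rho(j)=O\Big(\sqrt j\sum_{1\le2^i\le j}2^{i(\alpha-3/2)}\Big).
\end{equation}
If $k=1$, then $\FF$-free graphs contain no $K_{2,h}$, so the square of the adjacency matrix has row sums at most $hj$, and $\rho(j)\le\sqrt{hj}$. These bounds prove~\eqref{eq:Lambda}. In general $\FF$-free graphs contain no $K_{k+1,h}$, so~\eqref{eq:rho} and the K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{KST} give
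\begin{equation}\label{eq:KST}
\Lambda(j)=O(j^{1-c})\qquad\text{for some }c=c(\cP)>0.
\end{equation}

\begin{lemma}\label{lem:sub}
If $\ex(j,\FF)=O(j^\alpha)$, where $1\le\alpha<3/2$, then for every integer $J\ge1$,
\[
b(F,x)\le(x_1+\dots+x_k)\|x\|_1+O\big(J^{\alpha-3/2}\|x\|\,\|x\|_1+J^{k+1}\|x\|^2\big).
\]
\end{lemma}

\begin{proof}
Let $A$ be the set of the $J$ heaviest vertices. By Lemma~\ref{lem:dyadic}, the edges that avoid $A$ are covered by the first error term. As $F$ contains no $K_{k+1,h}$, at most $hJ^{k+1}$ vertices have more than $k$ neighbours in $A$. The edges spanned by these vertices and $A$ are covered by the second error term. For any other vertex, its neighbours in $A$ have total weight at most $x_1+\dots+x_k$.
\end{proof}

\begin{lemma}\label{lem:colour}
For every integer $J\ge1$, there is an admissible template $F'$ on at most $v(F)+1$ vertices, with weights $x'$, such that $\|x'\|_1=\|x\|_1$, $a(F',x')\le\|x\|^2/2$, and
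\[
b(F',x')\ge b(F,x)-O\big(J^{-1/2}\|x\|\,\|x\|_1+J^{k+1}\|x\|^2\big).
\]
\end{lemma}

\begin{proof}
Let $Y$ be the set of vertices of degree at most $k$ and let $A$ be the set of the $J$ heaviest vertices. Weights outside $A$ are at most $J^{-1/2}\|x\|$, so the edges from $Y$ to vertices outside $A$ have total weight at most $kJ^{-1/2}\|x\|\,\|x\|_1$. Divide $Y$ into $O(J^k)$ classes according to neighbourhoods in $A$. The edges between $A$ and the classes with fewer than $h$ members have total weight $O(J^{k+1}\|x\|^2)$. Among the other classes, choose one whose neighbourhood $S$ in $A$ is heaviest; if there are none, let $S=\emptyset$. Since $h>k$, the set $S$ is disjoint from $Y$.

Form $F'$ by colouring $F-Y$ black and adding a white vertex, joined to $S$, that carries the total weight of $Y$. The three numerical assertions follow. Suppose that some $H\in\HH^\circ$ has a fitting into $F'$. Send the preimages of the white vertex to distinct members of the chosen class (if $S=\emptyset$, there are no such preimages). The resulting fitting contradicts the tameness of $F$.
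\end{proof}

\section{Properties that contain all split graphs}\label{sec:split}

In this section $r=1$ and $k\ge1$.

\subsection{The order of magnitude}

If $\rho(N)\ge\sqrt N$, take an all-black $\FF$-free graph that attains $\rho(N)$, weighted by a non-negative principal eigenvector $x$ of norm $\ell$; note that $\|x\|_1\le\ell\sqrt N=n$. Otherwise, take a black vertex of weight $\ell$ joined to a white vertex of weight $n/2$. In both cases the template is admissible, with $a=\ell^2/2$ and $b=\Omega(\Lambda(N)\ell^2)$. Observation~\ref{obs:lower} and~\eqref{eq:stirling} give $|\Pnm|^{1/m}=\Omega(\Lambda(N)/L)$.

In any container, $Z$ meets $O(m)=o(\ell n)$ mixed edges. So Proposition~\ref{prop:average} and Lemma~\ref{lem:spectral} show that, for all $W\subseteq V$ and $j\ge2$,
\begin{equation}\label{eq:subset}
e_M(W)=O\Big(\Lambda(j)\big(e_E(W)+|W|^2/j+o(\ell^2)\big)\Big)+o(\ell n).
\end{equation}
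With $W=V$ and $j=N$, this reads $e(M)=O\big(\Lambda(N)(e(E)+\ell^2)\big)$. Now~\eqref{eq:vol} gives $|\Pnm|^{1/m}=O(\Lambda(N)/L)$, which proves the first assertion of Theorem~\ref{thm:count}(b). Comparing the lower bound with~\eqref{eq:vol} and with $\vol(M,E)\le\binom{e(M)+e(E)}m$, we also see that every large container satisfies
\begin{equation}\label{eq:large}
e(E)=O(\ell^2)\qquad\text{and}\qquad e(M)=\Theta\big(\Lambda(N)\ell^2\big)=\Omega(\ell n).
\end{equation}

\subsection{Stability}

Proposition~\ref{prop:average} controls $\|x\|$ and $b(F,x)$ only on average. To obtain structure, we need a single outcome that is good for both. Let $\dist(E)$ be the minimum of $|E\triangle E_\Pi|$ over all partitions $\Pi$ of the vertex set of $E$.

\begin{prop}\label{prop:key}
For every large container $(M,E)$, there is an admissible template $F$ on $O(n^{2\eps})$ vertices, with weights $w$, such that $\|w\|_1\le n$,
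\[
a(F,w)\le e(E)-\tfrac13\dist(E)+o(\ell^2),\qquad\text{and}\qquad b(F,w)\ge(1-o(1))\,e(M).
\]
\end{prop}

\begin{proof}
Lemma~\ref{lem:pivot}(c) is useful only when $\Delta(E)$ is small, so we treat the vertices of largest mixed degree in a separate first stage. Rank the vertices by decreasing $M$-degree. There is an integer $\omega$ with $\log\log N\le\omega\le\log N$ such that the vertices with ranks in $(\omega\ell,\omega^6\ell]$ have total $M$-degree $o(e(M))$, because the number of disjoint intervals of this form tends to infinity. Let $U_0$ consist of the first $\lfloor\omega\ell\rfloor$ vertices. Then
\begin{equation}\label{eq:gap}
\text{any $O(\omega^4\ell)$ vertices outside $U_0$ meet $o(e(M))$ mixed edges.}
\end{equation}
Let $U$ be the set of vertices in $U_0$ of $E$-degree at most $\omega\ell$, and let $W_0$ be the set of vertices outside $U_0$ of $E$-degree at most $\ell/\omega$. Both sets avoid $Z$. By~\eqref{eq:large}, we have omitted $O(\ell/\omega)$ vertices of $U_0$ and $O(\omega\ell)$ other vertices. Since also $|U|^2=o(\ell n)$, we have
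\begin{equation}\label{eq:UW}
D+e_M(W_0)=(1-o(1))\,e(M),
\end{equation}
where $D$ is the number of mixed edges between $U$ and $W_0$.

\medskip\noindent\textbf{Stage 1.}
Pad $E[U]$ with $\omega^3$ blocks, which adds $o(\ell^2)$ edges, and run the pivot process to obtain a weight vector $y$. Put $\nu^2=\Ex\|y\|^2$. By Lemma~\ref{lem:pivot}(b),
\begin{equation}\label{eq:nu}
\nu^2/2\le e_E(U)-\tfrac13\dist(E[U])+o(\ell^2).
\end{equation}
Let $y'=\nu y/\|y\|$. There are at most $\omega^3$ pivots, so $\nu/\|y\|=O(\omega^{1/2})$ and $\|y'\|_1=O(\omega^{3/2}\ell)$. Write $D(y)=\sum_{u\in U}y_ud_u$, where $d_u$ is the number of mixed edges from $u$ to $W_0$, and let $\cA$ be the event that $D(y')\ge D-\ell n/\omega$. We claim that $\Pr(\cA)\ge\omega^{-2}$. This is trivial if $D\le\ell n/\omega$. Otherwise it follows from $\Ex\|y\|\le\nu$ and
\[
D=\Ex[D(y)]\le\Big(D-\frac{\ell n}\omega\Big)\frac{\Ex\|y\|}\nu+\Pr(\cA)\cdot\omega\ell n.
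\]

\medskip\noindent\textbf{Stage 2.}
Obtain $W$ from $W_0$ by deleting the at most $\omega^4\ell$ vertices that are $E$-adjacent to a pivot from Stage 1. Pad $E[W]$ with $\lfloor n^{2\eps}\rfloor$ blocks to get a graph $E^+$ with $\Delta(E^+)=O(\ell/\omega)$, and run the pivot process on $E^+$ to obtain a weight vector $x$. Define
\[
Q(x)=\sum_{vv'\in M[W]\setminus E^+}x_vx_{v'}+\sum_{u\in U,\ v\in W,\ uv\in M}y'_ux_v.
\]
Condition on an outcome of Stage 1 in $\cA$. The deleted vertices contribute at most $\omega^4\ell\|y'\|_1=o(\ell n)$ to $D(y')$. So $Q(\one)\ge(1-o(1))e(M)$, by~\eqref{eq:gap} and~\eqref{eq:UW}. By Lemma~\ref{lem:pivot}(c) and~\eqref{eq:large},
\begin{equation}\label{eq:Qgood}
Q(x)\ge(1-\omega^{-1/4})\,Q(\one)
\end{equation}
with probability $1-O(\omega^{-1/2})$. By Markov's inequality, $\|x\|^2\le(1+\omega^{-1/4})\Ex\|x\|^2$ with probability at least $\omega^{-1/4}/2$, in which case Lemma~\ref{lem:pivot}(b) gives
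\begin{equation}\label{eq:xgood}
\|x\|^2/2\le e_E(W)-\tfrac13\dist(E[W])+o(\ell^2).
\end{equation}

Thus $\cA$, \eqref{eq:Qgood}, and~\eqref{eq:xgood} hold together with unconditional probability at least $\omega^{-3}>n^{-3\eps}$. Lemma~\ref{lem:early} applies to the pivots of the two stages together, so we may fix such an outcome in which the early pivots induce a tame subgraph $F_0$ of $M$. Give $F_0$ the weights $w^0=y'+x$. The other pivots have total weight $O(\omega n^{1-3\eps})$, so $b(F_0,w^0)\ge(1-o(1))e(M)$. Since
\[
\dist(E)\le\dist(E[U])+\dist(E[W])+e(E)-e_E(U)-e_E(W),
\]
inequalities~\eqref{eq:nu} and~\eqref{eq:xgood} give $\|w^0\|^2/2\le e(E)-\frac13\dist(E)+o(\ell^2)$. Finally, scale $w^0$ by a factor $1-o(1)$ so that its sum is at most $n$, and apply Lemma~\ref{lem:colour} with $J=\omega$.
\end{proof}

\begin{cor}\label{cor:stable}
Every large container satisfies $\vol(M,E)=e^{o(m)}|\Pnm|$ and $\dist(E)=o(\ell^2)$. Moreover, some pregraph given by Observation~\ref{obs:lower} has volume $e^{-o(m)}|\Pnm|$.
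\end{cor}

\begin{proof}
By~\eqref{eq:stirling}, the template in Proposition~\ref{prop:key} gives a pregraph of volume at least $\exp\big(L\,\dist(E)/9-o(m)\big)\vol(M,E)$. This volume is at most $|\Pnm|$, whereas $\vol(M,E)\ge e^{-o(m)}|\Pnm|$.
\end{proof}

In particular, a statement holds for almost all members of $\Pnm$ provided that, in each large container, it fails for only an $e^{-\Omega(m)}$ proportion of the graphs with $m$ edges.

\subsection{The decomposition into almost-cliques}

We now prove Theorem~\ref{thm:structure}(b), apart from (b1). Suppose that $\Lambda(j)=\Theta(j^\beta)$, so $\beta<1$ by~\eqref{eq:KST}. Fix a large container and a small constant $\delta>0$. Applying~\eqref{eq:subset} with $j=N/\delta$ and with $j=\delta^2N$, and using~\eqref{eq:large}, we obtain
\begin{align}
e_M(W)&=O\big(\delta^{1-\beta}e(M)\big)\qquad\text{if }e_E(W)\le\delta\ell^2,\label{eq:fewE}\\
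e_M(W)&=O\big(\delta^{2\beta}e(M)\big)\qquad\ \ \text{if }|W|\le2\delta n,\label{eq:smallW}
\end{align}
with implied constants independent of $\delta$.

By Corollary~\ref{cor:stable}, there is a partition $\Pi$ of $V$ with $|E\triangle E_\Pi|=o(\ell^2)$. The parts in which $E$ has density less than $1-\eta$ contain $o(\ell^2)$ pairs in total. Let $V_0$ be the union of these parts and of the parts of size less than $\delta n/N$, and let $V_1,\dots,V_t$ be the other parts. Then $e_E(V_0)\le\delta\ell^2$, so~\eqref{eq:fewE} gives $e_M(V_0)\le\eta\,e(M)/20$ if $\delta$ is small enough. As $e(E)=o(m)$, inequality~\eqref{eq:sample} shows that we have an $\eta$-decomposition of all but an $e^{-\Omega(m)}$ proportion of the graphs in the container. Furthermore, \eqref{eq:fewE} with $W=V$ implies that $e(E)=\Omega(\ell^2)$. Hence $\sum_{i\ge1}|V_i|^2=\Theta(\ell^2)$ for small $\delta$.

Suppose now that $\beta>1/2$. Cutting $V$ into $O(1/\delta)$ sets of size at most $\delta n$, we deduce from~\eqref{eq:smallW} that
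\begin{equation}\label{eq:nohub}
\text{any $\delta n$ vertices meet $O\big(\delta^{2\beta-1}e(M)\big)$ mixed edges.}
\end{equation}
The last assertion of (b2) follows from~\eqref{eq:nohub}, \eqref{eq:sample}, and a union bound over $2^n=e^{o(m)}$ vertex sets. The parts of size greater than $n/(\delta N)$ cover $O(\delta n)$ vertices. By~\eqref{eq:nohub}, if $\delta$ is small, we may move them into $V_0$ and still have $e_M(V_0)\le\eta\,e(M)/10$. The remaining parts have size $\Theta(n/N)$. They meet at least half of the mixed edges, so they cover $\Omega(n)$ vertices, again by~\eqref{eq:nohub}. Therefore $t=\Theta(N)$. \qed

\subsection{Below the exponent $3/2$}

Suppose that $\ex(j,\FF)=O(j^\alpha)$, where without loss of generality $1\le\alpha<3/2$. We prove the second assertion of Theorem~\ref{thm:count}(b) and Theorem~\ref{thm:structure}(b1).

Fix a large container and a set $W\subseteq V\setminus Z$. Apply Proposition~\ref{prop:average}, list the weights in decreasing order, and use Lemma~\ref{lem:sub} with $J=\lfloor\log N\rfloor$. Since $\Ex\|x\|^2=O(\ell^2)$, we get
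\begin{equation}\label{eq:subcrit}
e_M(W)\le n\,\Ex[x_1+\dots+x_k]+o(\ell n)\le n\sqrt{2k\,e_E(W)}+o(\ell n).
\end{equation}
Write $e(E)=\tau\ell^2$ and $e(M)=\mu\ell n$. Then $\tau=O(1)$ and $\Omega(1)\le\mu\le\sqrt{2k\tau}+o(1)$. By~\eqref{eq:ell} and~\eqref{eq:stirling},
\[
\vol(M,E)^{1/m}=(1+o(1))\,\mu\,e^{1-\tau/2}\,\ell n/m.
\]
The function $\sqrt{2k\tau}\,e^{1-\tau/2}$ has its unique maximum, $\sqrt{2ek}$, at $\tau=1$. This value is attained by the admissible star with $k$ black leaves of weight $w=\ell\sqrt{2/k}$ and a white centre of weight $n-kw$. The asymptotic formula follows, and every large container has $\tau=1+o(1)$ and $e(M)=(1+o(1))kwn$.

Take $W=V\setminus Z$. By Proposition~\ref{prop:average} and the first inequality in~\eqref{eq:subcrit},
\[
\Ex\Big[\sum_{i\le k}(x_i-w)^2+\sum_{i>k}x_i^2+\frac23|E[W]\triangle E_\Pi|\Big]\le2\ell^2-2kw^2+kw^2+o(\ell^2)=o(\ell^2).
\]
So there are disjoint sets $V_1,\dots,V_k$ of size $(1+o(1))w$ in which $E$ has density $1-o(1)$. They contain all but $o(\ell^2)$ edges of $E$. By~\eqref{eq:subcrit}, the set $V_0$ of all other vertices spans $o(\ell n)$ mixed edges, and~\eqref{eq:sample} shows as before that we have an $\eta$-decomposition. Finally, apply~\eqref{eq:sample} with $j=\lceil\eta w^2/2\rceil$ to the $O(\ell^2)$ mixed edges between the sets $V_1,\dots,V_k$. The resulting bound is $e^{-\Omega(L\ell^2)}=e^{-\Omega(m)}$, which gives the assertion about densities. \qed

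\section{The remaining properties}\label{sec:other}

\subsection{Properties that omit a bipartite graph and a split graph}

Suppose that $r=1$ and $k=0$. By Observation~\ref{obs:tame}, a tame graph has maximum degree less than $h$, and its non-isolated vertices induce an $\FF$-free graph. Hence $\rho<h$, and the adjacency matrix of every tame graph has operator norm at most $\rho$.

\begin{proof}[Proof of Theorem~\ref{thm:count}(c)]
We first show that in every container, $Z$ meets $o(m)$ mixed edges. Extend $Z$ to a set $Z'$ of size $\lceil8hm/n\rceil$, and suppose that $Z'$ meets $\Omega(m)$ mixed edges. Choose $R$ vertices of $Z'$ and $h$ vertices of $V$, uniformly and independently. By Jensen's inequality, all pairs between the two groups are mixed with probability $\Omega(1)$. With probability $1-o(1)$, the vertices are distinct and the second group is independent in $E$. When these events occur, the first group contains a clique or an independent set of $E$ of size $h$, and so the chosen vertices contain a potential copy of a split or a bipartite member of $\HH$. By Lemma~\ref{lem:cont}, however, this has probability $O\big((n/|Z'|)^hn^{-\sigma}\big)=O(n^{\eps h-\sigma})=o(1)$, a contradiction.

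Proposition~\ref{prop:average}, with $W=V\setminus Z$, now gives
\begin{equation}\label{eq:linear}
e(M)\le\rho\,e_E(W)-\frac\rho3\,\Ex|E[W]\triangle E_\Pi|+o(m).
\end{equation}
The upper bound follows, since
\begin{equation}\label{eq:gamma}
\vol(M,E)\le\gamma^{m-e(E)}(1+1/\gamma)^{e(M)}=\gamma^m(1+1/\gamma)^{e(M)-\rho e(E)}.
\end{equation}

For the lower bound, fix an $\FF$-free graph with largest eigenvalue $\rho'>0$, and let $\gamma'$ solve $\gamma'=(1+1/\gamma')^{\rho'}$. Colour the graph black and weight it by a non-negative principal eigenvector, so that $b=\rho'a$. Scale the weights so that $a+b/(1+\gamma')=m$; their sum is then $O(\sqrt m)=o(n)$. By Observation~\ref{obs:lower} and Stirling's formula, $|\Pnm|\ge(\gamma'-o(1))^m$. Now let $\rho'\to\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}(c)]
Fix a large container and let $W=V\setminus Z$. By~\eqref{eq:linear} and~\eqref{eq:gamma}, we have $e(M)=\rho\,e(E)+o(m)$, only $o(m)$ edges of $E$ meet $Z$, and there is a partition $\Pi=\{V_1,\dots,V_t\}$ of $W$ with $t\le n^{2\eps}$ and $|E[W]\triangle E_\Pi|=o(m)$. Also $e(E)=\Theta(m)$, as $m\le e(E)+e(M)$. It remains to locate the mixed edges. Fix $\Pi$ and put
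\[
n_i=|V_i|,\qquad E^+=E[W]\cup E_\Pi,\qquad M'=M[W]\setminus E_\Pi.
\]

Order $W$ uniformly at random and run the pivot process on $E^+$ by always taking the first remaining vertex. Let $x$ be its weight vector and $F\subseteq M'$ the tame graph in~\eqref{eq:F}. Let $u_i$ be the first vertex of $V_i$, so the $u_i$ are independent and uniform, and put $y=\sum_in_i\mathbf e_{u_i}$. We claim that
\begin{equation}\label{eq:couple}
\Ex\|x-y\|^2=o(m).
\end{equation}
Let $d(v)$ be the number of $E^+$-neighbours of $v$ outside its own part. A vertex $v\in V_i$ is removed in a step with pivot $u_i$ unless such a neighbour of $v$ or of $u_i$ precedes $u_i$. Given $u_i$, this exception has probability at most $(d(v)+d(u_i))/n_i$. Hence $\Ex\langle x,y\rangle\ge\|y\|^2-2\sum_vd(v)=\|y\|^2-o(m)$. By Lemma~\ref{lem:pivot}(b), $\Ex\|x\|^2\le\|y\|^2+o(m)$, and~\eqref{eq:couple} follows.

By~\eqref{eq:F} and~\eqref{eq:couple}, $\Ex\langle y,Fy\rangle\ge2e(M')-o(m)$. On the other hand,
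\[
\Ex\langle y,M'y\rangle=2e(M')=\rho\|y\|^2+o(m).
\]
The eigenvalues of $\rho I-F$ lie in $[0,2\rho]$, so we conclude that
\begin{equation}\label{eq:eigen}
\Ex\langle y,(M'-F)y\rangle=o(m)\qquad\text{and}\qquad\Ex\|\rho y-Fy\|^2=o(m).
\end{equation}
Put $S_i=\sum_jn_jM'(u_i,u_j)$. By~\eqref{eq:eigen} and the Cauchy--Schwarz inequality,
\[
\sum_in_i\,\Ex|S_i-\rho n_i|=o(m).
\]

Let $(u'_j)$ be an independent copy of $(u_j)$. Given $u_i$, the variables $\xi_{ij}=n_j\big(M'(u_i,u_j)-M'(u_i,u'_j)\big)$ are independent and symmetric, and so
\[
\Ex\max_j|\xi_{ij}|\le\Ex\Big|\sum_j\xi_{ij}\Big|\le2\,\Ex|S_i-\rho n_i|.
\]
For each $i$, fewer than $h$ indices $j$ satisfy $u_iu_j\in F$. Using the last two displays for these indices and~\eqref{eq:eigen} for the others, we obtain
\[
\sum_{i,j}n_in_j\,\Pr\big(u_iu_j\in M',\ u_iu'_j\notin M'\big)=o(m).
\]
Resampling the two endpoints one after the other, and using~\eqref{eq:eigen} once more, gives
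\[
\sum_{i,j}n_in_j\,\Pr\big(u'_iu'_j\in M',\ u_iu_j\notin F\big)=o(m).
\]
This sum is twice the expected number of edges of $M'$ that join parts $V_i$ and $V_j$ with $u_iu_j\notin F$. Fix an outcome for which this number and $\|\rho y-Fy\|^2$ are both $o(m)$, and let $F^*$ be the tame graph $\{ij:u_iu_j\in F\}$ on $\{1,\dots,t\}$.

Let $V_0$ be the union of $Z$, the parts that are isolated in $F^*$, and the parts in which $E$ has density less than $1-\eta$. The squares of the sizes of these parts sum to $o(m)$. Since $F^*$ has bounded norm, deleting them loses edges of $F^*$ of total weight $o(m)$. What remains of $F^*$ is $\FF$-free, and the vector $(n_i)$ has Rayleigh quotient $\rho-o(1)$ on it. All but $o(m)$ edges of $E\cup M$ lie inside the remaining parts or between adjacent ones, so every graph in the container has the required structure.
\end{proof}

\subsection{Properties that contain all bipartite graphs}

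\begin{proof}[Proof of Theorems~\ref{thm:count}(a) and~\ref{thm:structure}(a)]
Subgraphs of the $r$-partite Tur\'an graph give the lower bound. Choose $H\in\HH$ with $\chi(H)=r+1$. In any container, $M$ has $o(n^{v(H)})$ copies of $H$, since each is a potential copy or spans an edge of $E$. By the removal lemma~\cite{EFR}, deleting $o(n^2)$ edges makes $M$ free of $H$. The Erd\H{o}s--Stone theorem gives $e(M)\le(1-1/r+o(1))n^2/2$. By the stability theorem~\cite{Si}, if equality holds, then $M$ can be made $r$-partite by deleting a set $X$ of $o(n^2)$ edges. Now
\[
\vol(M,E)\le\binom{e(M)+e(E)}m\Big(\frac m{e(M)+e(E)}\Big)^{e(E)}.
\]
This proves the upper bound, and shows that in a large container equality does hold and $e(E)=o(m)$. The structural statement follows on applying~\eqref{eq:sample} to $X$.
\end{proof}

\subsection{The range of growth rates}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
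For (a), we may assume that $\cP$ contains all edgeless graphs. If it contains all bipartite graphs, then $|\Pnm|^{1/m}=\Theta(n^2/m)$. If it omits a bipartite graph and a split graph, apply Theorem~\ref{thm:count}(c) to the property defined by forbidding these two graphs. In the remaining case, split graphs give the lower bound. The upper bound follows from Theorem~\ref{thm:count}(b) and~\eqref{eq:KST}, applied with a single forbidden bipartite graph.

For (b), let $J\in\JJ$ and let $q$ be large. Replace each vertex of $J$ by a clique of size $q$ and each edge by a random bipartite graph of density $1/2$. With positive probability, the resulting graph $H_J$ has $\Omega(q^{v(J)})$ copies of $J$ that use one vertex from each clique, and none of the bipartite graphs contains $K_{u,u}$ with $u=\lceil3\log_2q\rceil$. In any partition of $H_J$ into cliques, the parts then contain only $O(q\log q)$ pairs of vertices from different original cliques. So some copy of $J$ has all its vertices in different parts. Thus every contraction of $H_J$ along cliques contains $J$, and $J$ is itself such a contraction.

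Similarly, every contraction of $K_{2q,2q}$ along cliques contains $K_{q,q}$, and hence a member of $\JJ$. The family $\HH=\{H_J:J\in\JJ\}\cup\{K_{2q,2q}\}$ is therefore as required.

Bukh and Conlon~\cite{BC} proved that for every rational $\alpha\in(1,2)$, some finite family $\JJ$ satisfies $\ex(j,\JJ)=\Theta(j^\alpha)$. The corresponding property has $k\ge1$, because its $\FF$-free graphs have unbounded degrees. By Theorem~\ref{thm:count}(b) and~\eqref{eq:Lambda}, these families give all rational $\beta\in[1/2,1)$. Triangle-free graphs give $\beta=1$.
\end{proof}

\section{Graphs with no induced $K_{s,t}$}\label{sec:Kst}

To reach the threshold, we replace Lemma~\ref{lem:cont} by a balanced supersaturation result, in the spirit of those of Morris and Saxton~\cite{MS} and of~\cite{MSS}. Implied constants in this section depend on $s$ and $t$.

\begin{lemma}\label{lem:supersat}
There is a constant $C_0\ge1$ such that the following holds if $\ell^2\ge n$. Let $(M,E)$ be a pregraph with $e(M)=qn^2$ and
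\begin{equation}\label{eq:dense}
q^sn^2\ge C_0\big(e(E)+\ell^2\big),
\end{equation}
and put $g=q^sn$. Then there is a rational probability distribution on the copies of $K_{s,t}$ in $M$ whose classes are independent in $E$, under which any $i$ given vertices lie in the first class and any $j$ given vertices lie in the second with probability
\[
O\big(\ell^{-2}g^{2-i-j}\big)\ \text{ if }i+j\ge2,\qquad\text{and}\qquad O\big(e(M)^{-1}(qn)^{1-i}g^{1-j}\big)\ \text{ if }i,j\ge1.
\]
\end{lemma}

\begin{proof}
Let $d=\lfloor qn/2\rfloor$. While at least half of the mixed edges remain, perform the following round. Find a non-empty set $Y$ that induces minimum degree at least $d$ in the remaining graph, choose a set $N_y\subseteq Y$ of $d$ neighbours of each $y\in Y$, and delete the edges from each $y$ to $N_y$. Summing over the rounds, we have $\sum|Y|d\ge e(M)/2$.

Select a round with probability proportional to $|Y|$. Choose $y_1\in Y$, then $x_1,\dots,x_s\in N_{y_1}$, and then $y_2,\dots,y_t$ in $\Gamma=\{y\in Y:x_1,\dots,x_s\in N_y\}$, each uniformly and independently. Given the round and the $x_i$, the vertex $y_1$ is also uniform in $\Gamma$, so the distribution is symmetric in the $y_j$. Put $g_Y=d^s|Y|^{1-s}/4$. In the given round, a tuple $(x_1,\dots,x_s)$ has probability $|\Gamma|/(|Y|d^s)$, so the event $\cA$ that $|\Gamma|\ge g_Y$ has probability at least $3/4$. In that round, the probability that $\cA$ holds and $x_1,\dots,x_i,y_1,\dots,y_j$ take prescribed values is at most
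\begin{equation}\label{eq:spread}
d^{-i}\ \text{ if }j=0,\qquad\text{and}\qquad|Y|^{-1}d^{-i}g_Y^{1-j}\ \text{ if }j\ge1.
\end{equation}

Since $s\ge2$ and $d\le|Y|\le n$, both $d$ and $g_Y$ are $\Omega(g)$, while $d^2$, $|Y|d$, and $|Y|g_Y$ are $\Omega(gn)$. So~\eqref{eq:spread} is $O\big((gn)^{-1}g^{2-i-j}\big)$ if $i+j\ge2$. In particular, the probability that $\cA$ holds and two vertices of the same class are equal or $E$-adjacent is $O\big((e(E)+n)/(gn)\big)$, which is at most $1/4$ if $C_0$ is large. We condition on $\cA$ and on the absence of such a pair, which at most doubles all probabilities. The first bound follows, as $gn\ge\ell^2$. If $i,j\ge1$, then the edge $x_1y_1$ determines the round, which is selected with probability at most $2|Y|d/e(M)$. Together with~\eqref{eq:spread}, this gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Kst}]
If $m\le\delta n^{2-\theta}$, then a random graph with at most $2m$ edges has $O(\delta^{st-1}m)$ copies of $K_{s,t}$ on average. The deletion argument of~\cite[Proposition~4.1]{MSS} therefore applies unchanged. It shows that for each $\eta>0$ there is a $\delta>0$ such that
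\begin{equation}\label{eq:deletion}
|\Pnm|\ge e^{-\eta m}\binom{\binom n2}m\qquad\text{whenever }n\le m\le\delta n^{2-\theta},
\end{equation}
which proves (a).

For (b), let $C=5(s+t)^2+1$ and $p=\ell^2/n^2\ge n^{-\theta}(\log n)^{C-1}$. Consider a pregraph that satisfies~\eqref{eq:dense}. To each copy in Lemma~\ref{lem:supersat}, associate the pair $(A_0,A_1)$, where $A_1$ is its edge set and $A_0$ is the set of mixed edges inside its classes. Condition on the most likely value $k_0$ of $|A_0|$ and clear denominators. This gives a $(k_0,st)$-uniform hypergraph on the $v=e(M)$ mixed edges, which is satisfied by $G\cap M$ for every $G\in\Pnm$ in the pregraph.

We claim that~\eqref{eq:codeg} holds with $K=(\log n)^2$ and $B=\lceil m/(\log n)^5\rceil$. It suffices to show that $i_0$ given pairs lie in $A_0$ and $i_1$ given pairs lie in $A_1$ with probability at most
\[
(\log n)^{2-5(i_0+i_1-1)}\,m^{i_1-1}v^{-i_1}.
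\]
For $(i_0,i_1)=(0,1)$ the probability is $O(1/v)$, and for $(1,0)$ it is $O(L/m)$. If $i_0\ge2$ and $i_1=0$, it is $O(L/(mg))$, which is enough as $g\ge\ell^2/n\ge n^{1/3}$.

In all other cases, the given pairs span $i\ge1$ vertices of the first class and $j\ge1$ of the second, with $i+j\ge3$ and $i_1\le ij$; there are $O(1)$ ways to assign the classes. Note that $m/v\ge p/q$ and $p\le q^s\le q$. By the second bound in Lemma~\ref{lem:supersat}, it is thus enough to check that
\[
(p/q)^{ij-1}(qn)^{i-1}g^{j-1}=p^{ij-1}q^{(s-i)(j-1)}n^{i+j-2}\ge(\log n)^{C-1}.
\]
Since $q\ge p^{1/s}$, this follows from the inequality
\[
ij-1+(s-i)(j-1)/s\le(i+j-2)/\theta\qquad(1\le i\le s,\ 1\le j\le t).
\]
Both sides are affine in each variable, so we need only check the four corners. Equality holds at $(1,1)$ and $(s,t)$, and the other two corners follow from $1/\theta\ge(s+1)/2\ge2-1/s$. This proves the claim.

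Starting from $M=K_n$, apply Theorem~\ref{thm:MSS} repeatedly, discarding pregraphs with $e(E)>m$ and stopping when~\eqref{eq:dense} fails. Each application produces $\exp\big(O(m/(\log n)^4)\big)$ pregraphs. In each of them, either an $\Omega(1/K)$ proportion of $M$ has been deleted or $\Omega(m/K)$ edges have moved from $M$ to $E$. So the recursion has depth $O((\log n)^3)$, and we end with $e^{o(m)}$ pregraphs that cover $\Pnm$ and violate~\eqref{eq:dense}. Each has $e(M)=O\big(N^{1-1/s}(e(E)+\ell^2)\big)$, and~\eqref{eq:vol} gives $|\Pnm|^{1/m}=O(N^{1-1/s}/L)$, which is (b).

For (c), if $s=2$, then the split graphs with a fixed clique of size $\lfloor\ell\rfloor$ give the lower bound, by~\eqref{eq:stirling}. If $s\ge3$, then every non-trivial contraction of $K_{s,t}$ along cliques contains a triangle, so bipartite $K_{s,t}$-free graphs are $\FF$-free. Take such a graph with at most $N$ vertices and $\Omega(N^{2-1/s})$ edges, and replace its vertices by cliques of size $\lfloor n/N\rfloor$. As in Observation~\ref{obs:lower}, we obtain a pregraph that contains only members of $\cP$, with $e(E)\le\ell^2/2$ and $e(M)=\Omega(N^{1-1/s}\ell^2)$. Again~\eqref{eq:stirling} applies.

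Finally, in a graph that is $1/4$-close to a split graph, some set of at most $2\sqrt m$ vertices meets at least $3m/4$ edges. The number of such graphs is at most
\[
2^n\sum_{j\le m/4}\binom{2\sqrt m\,n}{m-j}\binom{n^2}j=e^{O(m)}(n^2/m)^{5m/8},
\]
which is $o(|\Pnm|)$ when $s\ge3$, since $5/8<1-1/s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
The probability of having $m$ edges is proportional to $\varphi(m)=|\Pnm|(p/(1-p))^m$. For all $m\ge n^{2-\theta}(\log n)^C$ we have $|\Pnm|^{1/m}=O((n^2/m)^{1-1/s})$; this is trivial when $m=\Omega(n^2)$ and follows from Theorem~\ref{thm:Kst}(b) otherwise. So $\varphi(m)\le1$ for these $m$. Let $m_0=\lfloor\delta n^{2-\theta}\rfloor$, where $\delta$ is a small constant. By~\eqref{eq:deletion}, $\varphi(m_0)\ge(pn^2/m_0)^{m_0}\ge\delta^{-m_0}$. If $m\le m_0/2$, then counting all graphs with $m$ edges gives $\varphi(m)\le(4pn^2/m_0)^{m_0/2}\le(4\delta)^{m_0/2}\varphi(m_0)$. The corollary follows on summing over $m$.
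\end{proof}

\section{Concluding remarks and open problems}\label{sec:open}

\subsection{The edges between the cliques}

In the situation of Theorem~\ref{thm:structure}(b2), we have found the almost-cliques of a typical graph, and by Corollary~\ref{cor:stable} a single template accounts for $|\Pnm|$ up to a factor $e^{o(m)}$. We have not proved that the edges between the almost-cliques follow a single template, as they do in (b1) and (c).

\begin{conj}
In Theorem~\ref{thm:structure}(b2), a.a.s.\ there are an $\eta$-decomposition of $G$ and an $\FF$-free graph $F$ on $\{1,\dots,t\}$ such that all but $\eta m$ edges of $G$ lie between sets $V_i$ and $V_j$ with $ij\in F$.
\end{conj}

It would also be interesting to remove the assumption that $\Lambda(j)=\Theta(j^\beta)$, and to find the best template when $\ex(j,\FF)=\Theta(j^{3/2})$. In that case, which includes $K_{2,t}$ for $t\ge3$, a few large cliques and many small cliques give the same value of $|\Pnm|^{1/m}$ up to a constant factor.

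\subsection{Thresholds and infinite families}

We do not know the largest $\eps$ for which Theorem~\ref{thm:count} holds, even when a single bipartite graph $H$ is forbidden. Theorem~\ref{thm:Kst} suggests asking for which $H$ it is the reciprocal of the $2$-density. For properties that are not finitely defined, we have proved only the trichotomy of Corollary~\ref{cor:range}(a). Our method sees only forbidden graphs of bounded order, and a finer result would have to account for those whose order grows with $n^2/m$.

\begin{thebibliography}{99}

\bibitem{ACN} N.~Ailon, M.~Charikar, and A.~Newman, \emph{Aggregating inconsistent information: ranking and clustering}, J. ACM \textbf{55} (2008), Article 23.

\bibitem{Al} V.~E. Alekseev, \emph{On the entropy values of hereditary classes of graphs}, Discrete Math. Appl. \textbf{3} (1993), 191--199.

\bibitem{ABBM} N.~Alon, J.~Balogh, B.~Bollob\'as, and R.~Morris, \emph{The structure of almost all graphs in a hereditary property}, J. Combin. Theory Ser. B \textbf{101} (2011), 85--110.

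\bibitem{ARS} N.~Alon, L.~R\'onyai, and T.~Szab\'o, \emph{Norm-graphs: variations and applications}, J. Combin. Theory Ser. B \textbf{76} (1999), 280--290.

\bibitem{BMS} J.~Balogh, R.~Morris, and W.~Samotij, \emph{Independent sets in hypergraphs}, J. Amer. Math. Soc. \textbf{28} (2015), 669--709.

\bibitem{BT97} B.~Bollob\'as and A.~Thomason, \emph{Hereditary and monotone properties of graphs}, The Mathematics of Paul Erd\H{o}s II, Springer, 1997, 70--78.

\bibitem{BT00} B.~Bollob\'as and A.~Thomason, \emph{The structure of hereditary properties and colourings of random graphs}, Combinatorica \textbf{20} (2000), 173--202.

\bibitem{BTW} J.~B\"ottcher, A.~Taraz, and A.~W\"urfl, \emph{Perfect graphs of fixed density: counting and homogeneous sets}, Combin. Probab. Comput. \textbf{21} (2012), 661--682.

\bibitem{Br} W.~G. Brown, \emph{On graphs that do not contain a Thomsen graph}, Canad. Math. Bull. \textbf{9} (1966), 281--285.

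\bibitem{BC} B.~Bukh and D.~Conlon, \emph{Rational exponents in extremal graph theory}, J. Eur. Math. Soc. \textbf{20} (2018), 1747--1757.

\bibitem{CRT} E.~Cand\`es, J.~Romberg, and T.~Tao, \emph{Stable signal recovery from incomplete and inaccurate measurements}, Comm. Pure Appl. Math. \textbf{59} (2006), 1207--1223.

\bibitem{Er} P.~Erd\H{o}s, \emph{On extremal problems of graphs and generalized graphs}, Israel J. Math. \textbf{2} (1964), 183--190.

\bibitem{EFR} P.~Erd\H{o}s, P.~Frankl, and V.~R\"odl, \emph{The asymptotic number of graphs not containing a fixed subgraph and a problem for hypergraphs having no exponent}, Graphs Combin. \textbf{2} (1986), 113--121.

\bibitem{EKR} P.~Erd\H{o}s, D.~J. Kleitman, and B.~L. Rothschild, \emph{Asymptotic enumeration of $K_n$-free graphs}, Colloquio Internazionale sulle Teorie Combinatorie, Tomo II, Accad. Naz. Lincei, 1976, 19--27.

\bibitem{Fu} Z.~F\"uredi, \emph{A proof of the stability of extremal graphs, Simonovits' stability from Szemer\'edi's regularity}, J. Combin. Theory Ser. B \textbf{115} (2015), 66--71.

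\bibitem{KST} T.~K\H{o}v\'ari, V.~T. S\'os, and P.~Tur\'an, \emph{On a problem of K. Zarankiewicz}, Colloq. Math. \textbf{3} (1954), 50--57.

\bibitem{MT10} E.~Marchant and A.~Thomason, \emph{Extremal graphs and multigraphs with two weighted colours}, Fete of Combinatorics and Computer Science, Bolyai Soc. Math. Stud. \textbf{20}, 2010, 239--286.

\bibitem{MT11} E.~Marchant and A.~Thomason, \emph{The structure of hereditary properties and 2-coloured multigraphs}, Combinatorica \textbf{31} (2011), 85--93.

\bibitem{MM} R.~R. Martin and T.~McKay, \emph{On the edit distance from $K_{2,t}$-free graphs (extended version)}, arXiv:1012.0800.

\bibitem{MSS} R.~Morris, W.~Samotij, and D.~Saxton, \emph{An asymmetric container lemma and the structure of graphs with no induced $4$-cycle}, J. Eur. Math. Soc. \textbf{26} (2024). Statement numbers refer to arXiv:1806.03706.

\bibitem{MS} R.~Morris and D.~Saxton, \emph{The number of $C_{2\ell}$-free graphs}, Adv. Math. \textbf{298} (2016), 534--580.

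\bibitem{PvdP} W.~Perkins and S.~van der Poel, \emph{The typical structure of dense claw-free graphs}, preprint, 2025.

\bibitem{vdP} S.~van der Poel, \emph{Excluding an induced star in dense random graphs}, arXiv:2606.22661.

\bibitem{PS} H.~J. Pr\"omel and A.~Steger, \emph{Excluding induced subgraphs: quadrilaterals}, Random Structures Algorithms \textbf{2} (1991), 55--71.

\bibitem{ST} D.~Saxton and A.~Thomason, \emph{Hypergraph containers}, Invent. Math. \textbf{201} (2015), 925--992.

\bibitem{Si} M.~Simonovits, \emph{A method for solving extremal problems in graph theory, stability problems}, Theory of Graphs (Tihany, 1966), Academic Press, 1968, 279--319.

\end{thebibliography}

\end{document}
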